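\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ex}{\mathrm{exact}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

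\title{Compact $\Spin(7)$-manifolds with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact space with holonomy $\Spin(7)$ whose only singularity is an isolated conical point, not of orbifold type, and we show that it is a limit of smooth compact manifolds with holonomy $\Spin(7)$. To our knowledge, all earlier compact Ricci-flat spaces with such singularities are locally Calabi--Yau. The main tool is a criterion for a conical singularity to survive a gluing construction performed elsewhere: on its nearly $G_2$ link, the operator $d*$ should have no eigenvalue in $[-4,0)$ on exact 4-forms of type 27. We verify this for quotients of the Stiefel manifold $V_{5,2}$, and we find one of the resulting cones on a hypersurface of degree 14 in $\PP(1,1,1,1,4,6)$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
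\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Exceptional holonomy and singularities}
For any class of Ricci-flat manifolds, one would like to know which singular spaces lie at the edge of the moduli space. After orbifold points, the simplest candidates are \emph{isolated conical singularities}, near which the metric approaches a non-flat cone over a smooth link. Such cones have been present in exceptional holonomy from the start \cite{BS}, and they play a prominent role in M-theory \cite{AW,GS}. It has nevertheless remained an open problem whether a \emph{compact} space with holonomy $G_2$ or $\Spin(7)$ can have a singularity of this kind.

Much is known around this problem. In the $G_2$ case, the desingularization and deformation theories were developed ahead of any compact example \cite{Kar,KL}. Non-compact examples were found by cohomogeneity one methods, in \cite{FHN} for $G_2$ and in \cite{Leh2} for $\Spin(7)$. Hein--Sun \cite{HS} gave the first compact Ricci-flat examples, which are Calabi--Yau. Chen \cite{Chen} proposed using nodal Calabi--Yau metrics as the input of a gluing construction for holonomy $G_2$. There the singularities lie along circles, and he found an infinite-dimensional obstruction space.

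In this article we solve the existence problem for holonomy $\Spin(7)$.

\subsection{Main results}
We first give a condition on the link of a conical singularity which ensures that it persists, with the same cone, when other singular points are resolved. The condition is that a first-order operator on the link has no eigenvalues in a certain interval. We verify it for a family of non-flat cones.

We then find a Calabi--Yau 4-fold which contains one of these cones and also has the orbifold point and antiholomorphic involution required by Joyce's construction \cite{Joy99}. Resolving the orbifold point of the quotient enlarges the holonomy to $\Spin(7)$ and leaves the conical point in place. A second gluing exhibits the result as a limit of smooth manifolds.

\subsection{Nearly \texorpdfstring{$G_2$}{G2} links and the gap condition}
The link of a $\Spin(7)$-cone is a compact 7-manifold $\Sigma$ with a \emph{nearly $G_2$-structure}: a positive 3-form $\varphi$ with $d\varphi=4\psi$, where $\psi=*\varphi$. Let $\Omega^3_{27}$ be the space of 3-forms whose products with $\varphi$ and $\psi$ vanish, and let $\Omega^4_{27,\ex}$ be the space of exact forms in $*\Omega^3_{27}$.

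Lotay--Stein \cite{LS} split the exact 4-forms on $\Sigma$ into $\Omega^4_{27,\ex}$ and a complement on which the spectrum of $d*$ is explicit. They used this to detect instability of $\varphi$ under a Laplacian co-flow, through eigenvalues of $d*$ on $\Omega^4_{27,\ex}$ in an interval lying just below $-4$. We apply their idea to a different kind of stability, which is governed by the adjacent interval.

\begin{definition}\label{dfn:gap}
We say that $(\Sigma,\varphi)$ satisfies the \emph{gap condition} if $d*$ has no eigenvalue in $[-4,0)$ on $\Omega^4_{27,\ex}$.
\end{definition}

Eigenvalues in $[-4,0)$ correspond to infinitesimal deformations of the cone which are square-integrable near the vertex but do not decay there. The splitting of \cite{LS} shows that, under the gap condition, all of them are Lie derivatives.

\subsection{Summary}
In \S\ref{sec:prelim} we define \emph{$\Spin(7)$-conifolds}, which are compact spaces with isolated conical singularities, and \emph{asymptotically conical} (AC) $\Spin(7)$-manifolds. In \S\ref{sec:cones} we turn the gap condition into a decay estimate. This leads in \S\ref{sec:gluing} to the persistence criterion.

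\begin{theorem}\label{thm:gluing}
Let $(Z,\Phi)$ be a $\Spin(7)$-conifold with singular points $p_1,\dots,p_k$ and $q_1,\dots,q_l$, where $l\geq 0$. Suppose that
\begin{enumerate}
\item the cone at each $p_i$ is the asymptotic cone of an AC $\Spin(7)$-manifold $X_i$ of rate $\nu<-4$;
\item the link at each $q_j$ satisfies the gap condition.
\end{enumerate}
Let $M$ be obtained from $Z$ by replacing a neighbourhood of each $p_i$ with $X_i$. Then for small $t>0$ there is a torsion-free structure $\tilde\Phi_t$ making $M$ a $\Spin(7)$-conifold with singular points $q_1,\dots,q_l$, and with the same cones at these points as $Z$. As $t\to0$, $(M,\tilde\Phi_t)$ converges to $(Z,\Phi)$ in the Gromov--Hausdorff sense, and in $C^2$ on compact subsets of the smooth locus of $Z$.
\end{theorem}

The Stiefel manifold $V_{5,2}=\SO(5)/\SO(3)$ is the link of the Calabi--Yau cone $\{\sum w_i^2=0\}\subset\CC^5$, and so carries a circle of nearly $G_2$-structures. They are preserved by the group $\mu_3$ of cube roots of unity, acting by scalars.

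\begin{theorem}\label{thm:gap}
Each of these nearly $G_2$-structures satisfies the gap condition on $V_{5,2}/\mu_3$, and hence on every nearly $G_2$-manifold covered by $V_{5,2}/\mu_3$.
\end{theorem}

In \S\ref{sec:CY} we combine these results to prove our main theorem.

\begin{theorem}\label{thm:main}
There is a compact $\Spin(7)$-conifold $M$, with exactly one singular point, whose smooth locus is simply connected and has holonomy equal to $\Spin(7)$. The link of the singular point is $V_{5,2}/\Gamma$, for a group $\Gamma$ of order $12$ acting freely. In particular, the cone is not flat and $M$ is not an orbifold.
\end{theorem}

\begin{theorem}\label{thm:limit}
The space $M$ in Theorem \ref{thm:main} is the Gromov--Hausdorff limit of a family of metrics with holonomy $\Spin(7)$ on a smooth compact 8-manifold.
\end{theorem}

\begin{remark}
The Calabi--Yau metric from which we start is known to be conical by Zhang's local version \cite{Zhang} of the Hein--Sun theorem. We state this input as Proposition \ref{prop:CY}.
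\end{remark}

\begin{remark}
The cone in Theorem \ref{thm:main} is not K\"ahler, but its restricted holonomy is $\SU(4)$. We do not obtain compact examples whose cone itself has holonomy $\Spin(7)$, and we do not settle the existence problem for holonomy $G_2$.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{\texorpdfstring{$\Spin(7)$}{Spin(7)}-structures}
We take the following facts from \cite[\S10.5]{Joy00}. A \emph{$\Spin(7)$-structure} on an 8-manifold is a 4-form $\Phi$ modelled at each point on $dx^0\wedge\varphi_0+\psi_0$, where $\varphi_0,\psi_0$ are the standard $G_2$-forms on $\R^7$. It determines a metric and an orientation, for which it is self-dual. It is parallel if and only if it is closed, and is then called \emph{torsion-free}. A Calabi--Yau 4-fold with K\"ahler form $\omega$ and normalized holomorphic volume form $\Omega$ has the torsion-free structure $\frac12\omega^2+\Re\Omega$.

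The tangent space at $\Phi$ to the $\mathrm{GL}(8,\R)$-orbit of $\Phi$ is $\Lambda^4_T=\mathfrak{gl}(8,\R)\cdot\Phi$. It contains the space of anti-self-dual (ASD) forms, which equals $\mathrm{Sym}^2_0\cdot\Phi$. There is a smooth equivariant retraction $\Theta$ from a neighbourhood of the orbit onto the orbit. For small $\eta\in\Lambda^4_T$ we therefore have
\begin{equation}\label{eq:Theta}
\Theta(\Phi+\eta)=\Phi+\eta-\cN(\eta),
\end{equation}
where $\cN$ is smooth and vanishes to second order at $0$.

\begin{lemma}\label{lem:Lie}
Let $\Phi$ be torsion-free. For any vector field $X$, the form $\cL_X\Phi$ is a closed section of $\Lambda^4_T$. It is ASD if $X=\nabla u$ for a harmonic function $u$.
\end{lemma}
\begin{proof}
We have $\cL_X\Phi=d(X\lrcorner\Phi)=(\nabla X)\cdot\Phi$, and $\nabla^2u$ is symmetric and trace-free.
\end{proof}

\subsection{Cones and conifolds}
Let $(\Sigma,\varphi)$ be a compact connected nearly $G_2$-manifold with $d\varphi=4\psi$. The cone $C=(0,\infty)\times\Sigma$ has the torsion-free structure and metric
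\[
\Phi_C=r^3dr\wedge\varphi+r^4\psi,\qquad g_C=dr^2+r^2g_\Sigma .
\]
Put $B_\epsilon=\{0<r<\epsilon\}$. For a tensor $T$ on an end of $C$, the notation $T=O(r^\lambda)$ means that $r^{j-\lambda}|\nabla^jT|$ is bounded for every $j\geq0$, with respect to $g_C$. We call $T$ \emph{homogeneous of rate $\lambda$} if $r^{-\lambda}T$ is parallel along the rays.

\begin{definition}
A \emph{$\Spin(7)$-conifold} is a compact connected space $Z$ which, away from finitely many points, is a smooth 8-manifold $Z^\circ$ with a torsion-free structure $\Phi$. Each singular point must have a punctured neighbourhood identified with some $B_\epsilon\subset C$, the point corresponding to $r=0$, so that $\Phi-\Phi_C=O(r^{\delta_0})$ for some $\delta_0>0$.

A smooth manifold $X$ with a torsion-free structure $\Phi_X$ is \emph{AC of rate $\nu<0$} if the complement of a compact domain is identified with $\{r>R\}\subset C$ so that $\Phi_X-\Phi_C=O(r^\nu)$.
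\end{definition}

The next two lemmas concern a metric $g$ on $B_\epsilon$ with $g-g_C=O(r^\delta)$, where $\delta>0$.

\begin{lemma}\label{lem:parallel}
If $T$ is a $g$-parallel tensor, then $T=T_C+O(r^\delta)$ for a $g_C$-parallel tensor $T_C$.
\end{lemma}
\begin{proof}
We have $\nabla^CT=O(r^{\delta-1})$. Integrating along rays gives $T=T_C+O(r^\delta)$ with $T_C$ homogeneous of rate $0$. Then $\nabla^CT_C$ is homogeneous of rate $-1$ and is $O(r^{\delta-1})$, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:equivariant}
Let $\sigma$ be a $g$-isometric involution of a neighbourhood of the vertex, fixing the vertex. After a change of coordinates of the form $\exp v$ with $v=O(r^{1+\delta})$, we have $\sigma(r,y)=(r,\sigma_0y)$ for an isometric involution $\sigma_0$ of $\Sigma$.
\end{lemma}
\begin{proof}
Let $G$ be the isometry group of $\Sigma$, acting on $C$, and put $\sigma_k(x)=2^k\sigma(2^{-k}x)$ on $A=\{\frac14\le r\le4\}$. The $g$-distance to the vertex is $\sigma$-invariant and differs from $r$ by at most a multiple of $r^{1+\delta}$. Hence $r\circ\sigma_k-r$ is uniformly of size $2^{-k\delta}$. Each $\sigma_k$ is an isometry of a rescaling of $g$. So the $\sigma_k$ are bounded in every $C^j(A)$, and $\sigma_k^*g_C-g_C$ is of size $2^{-k\delta}$ in every $C^j(A)$.

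Any subsequential limit of the $\sigma_k$ preserves $g_C$ and $r$, so it lies in $G$. For large $k$ we can thus write $\sigma_k=a_k\circ\exp v_k$, with $a_k\in G$, where $v_k\to0$ smoothly and $v_k$ is $L^2(A)$-orthogonal to the Lie algebra of $G$. This Lie algebra is the kernel of $v\mapsto(\cL_vg_C,dr(v))$, so Korn's inequality gives
\[
\|v_k\|_{H^{j+1}(A)}\le K_j\big(\|\cL_{v_k}g_C\|_{H^j(A)}+\|dr(v_k)\|_{L^2(A)}\big)\le K_j'\big(2^{-k\delta}+\|v_k\|^2_{H^{j+1}(A)}\big)
\]
for large $j$. Therefore $v_k$ is of size $2^{-k\delta}$ in every $C^j(A)$. Comparing consecutive annuli shows that the distance from $a_k$ to $a_{k+1}$ is of the same size. So $a_k$ converges to an involution $\sigma_0$, and $\sigma=\sigma_0\circ\exp(2v)$ with $v=O(r^{1+\delta})$. The map $h=\exp v$ sends $x$ to the midpoint of $x$ and $\sigma_0\sigma(x)$, and hence $h\circ\sigma=\sigma_0\circ h$.
\end{proof}

\subsection{Weighted spaces}
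Given a positive function $\varrho$, we write $[T]_{k,x}$ for the $C^{k,1/2}$ norm of $T$ on the ball of radius $c\varrho(x)$ about $x$, with derivatives of order $j$ multiplied by $\varrho(x)^j$ (including the H\"older seminorm, for which $j=k+\frac12$). Here $c>0$ is small and fixed. On subsets of a cone we take $\varrho=r$, and define $C^{k,1/2}_\lambda$ by the norm $\sup_xr(x)^{-\lambda}[T]_{k,x}$.

Let $D_C=d+d^*$ act on forms of all degrees on $C$. Up to Clifford multiplication by $dr$, it equals $\nabla_{\partial_r}+r^{-1}A$ for a self-adjoint elliptic operator $A$ on $\Sigma$. So the rates of homogeneous solutions of $D_C\zeta=0$ form a discrete set $\cD\subset\R$, and there are no logarithmic solutions. The following is standard \cite{LM,MP}.

\begin{proposition}\label{prop:standard}
\textup{(i)} For $\lambda$ outside a discrete set, the Laplacian on functions is an isomorphism $C^{2,1/2}_\lambda(C)\to C^{0,1/2}_{\lambda-2}(C)$.

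\textup{(ii)} Let $\lambda<\lambda'$ with $\lambda'\notin\cD$. If $\eta\in C^{2,1/2}_\lambda(B_\epsilon)$ and $D_C\eta\in C^{1,1/2}_{\lambda'-1}(B_\epsilon)$, then
\[
\eta=\sum_{\mu\in\cD\cap[\lambda,\lambda')}\zeta_\mu+\eta',\qquad \eta'\in C^{2,1/2}_{\lambda'}(B_\epsilon),
\]
where $\zeta_\mu$ is homogeneous of rate $\mu$ and $D_C\zeta_\mu=0$. The norms of $\zeta_\mu$ and $\eta'$ are bounded by a constant times the sum of the norms of $\eta$ and $D_C\eta$.
\end{proposition}

\section{Analysis near a conical singularity}\label{sec:cones}

In \S\ref{sec:gluing} the linearized torsion-free equation will be solved by an ASD form which is only known to lie in $L^2$. Here we show that, under the gap condition, such a form decays at the singular point once a Lie derivative has been subtracted.

\subsection{The operator \texorpdfstring{$d*$}{d*} and closed anti-self-dual forms}
Let $\cK_\lambda$ be the space of closed ASD 4-forms on $C$ which are homogeneous of rate $\lambda$. These spaces also govern deformations of AC $\Spin(7)$-manifolds \cite{Leh1}. A homogeneous ASD form is determined by its pull-back $\gamma$ to $\{r=1\}$, namely $\zeta=r^{4+\lambda}(\gamma-\frac{dr}{r}\wedge*\gamma)$. It is closed if and only if
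\begin{equation}\label{eq:link}
d\gamma=0\quad\text{and}\quad d{*\gamma}=-(4+\lambda)\gamma .
\end{equation}
So the rates $-4<\lambda\le0$ correspond to the eigenvalues of $d*$ in $[-4,0)$ on exact 4-forms.

Write $\Omega^3_1\oplus\Omega^3_7$ for the space of 3-forms $f\varphi+X\lrcorner\psi$. We state the result of Lotay--Stein in the range that we need, using $*(df\wedge\varphi)=-\nabla f\lrcorner\psi$.

\begin{proposition}[{\cite[Propositions 3--5]{LS}}]\label{prop:LS}
There is an $L^2$-orthogonal splitting
\[
\Omega^4_{\ex}=d(\Omega^3_1\oplus\Omega^3_7)\oplus\Omega^4_{27,\ex},
\]
which is preserved by $d*$. The $(-m)$-eigenspace of $d*$ in the first summand is zero for $0<m\le3$. For $3<m\le4$ it consists of the forms
\begin{equation}\label{eq:gauge}
d\big((m-2)f\varphi+\nabla f\lrcorner\psi\big),\qquad\text{where}\quad\Delta f=(m-2)(m+4)f .
\end{equation}
\end{proposition}

The condition on $f$ says that $u=r^{m-2}f$ is harmonic on $C$, and \eqref{eq:gauge} is the pull-back of $\cL_{\nabla u}\Phi_C=d(\nabla u\lrcorner\Phi_C)$ to $\{r=1\}$. By Lemma \ref{lem:Lie}, $\cL_{\nabla u}\Phi_C$ lies in $\cK_{m-4}$. This has the following consequence.

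\begin{lemma}\label{lem:modes}
Suppose that $\Sigma$ satisfies the gap condition. Then $\cK_\lambda=0$ for $-4<\lambda\le-1$. For $-1<\lambda\le0$, every element of $\cK_\lambda$ is $\cL_{\nabla u}\Phi_C$ for a harmonic function $u$ which is homogeneous of rate $\lambda+2$.
\end{lemma}

\subsection{Harmonic functions}
For the rest of this section, $\Phi$ is a torsion-free structure near the vertex, with metric $g$, such that $\Phi-\Phi_C=O(r^{\delta_0})$. Let $\cU$ be the finite-dimensional space spanned by the homogeneous harmonic functions on $C$ with rates in $(1,2]$.

\begin{lemma}\label{lem:harmonic}
There are $\delta_1\in(0,\delta_0]$, an arbitrarily small $\epsilon>0$, and a linear map $u\mapsto\hat u$ from $\cU$ to the $g$-harmonic functions on $B_{2\epsilon}$, with the following property. If $u$ has rate $\lambda+2$, then
\begin{equation}\label{eq:hatu}
\cL_{\nabla\hat u}\Phi=\cL_{\nabla u}\Phi_C+O(r^{\lambda+\delta_1}),
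\end{equation}
where the gradients are taken with respect to $g$ and $g_C$ respectively.
\end{lemma}
\begin{proof}
Choose $\delta_1$ so that Proposition \ref{prop:standard}(i) applies to each of the finitely many weights $\lambda+2+\delta_1$. Use a cut-off function to form a metric $g'$ on $C$ equal to $g$ on $B_{2\epsilon}$ and to $g_C$ outside $B_{3\epsilon}$. The operator norm of $\Delta_{g'}-\Delta_{g_C}$ is at most a multiple of $\epsilon^{\delta_0}$, so $\Delta_{g'}$ is also an isomorphism at these weights if $\epsilon$ is small. Since $\Delta_{g'}u\in C^{0,1/2}_{\lambda+\delta_1}(C)$, we can solve $\Delta_{g'}v=\Delta_{g'}u$ with $v\in C^{2,1/2}_{\lambda+2+\delta_1}(C)$. Schauder estimates give $v=O(r^{\lambda+2+\delta_1})$, and we set $\hat u=u-v$.
\end{proof}

\subsection{The decay estimate}
Fix $\delta\in(0,\delta_1)$ with $\cD\cap(0,\delta]=\emptyset$, and fix a norm on $\cU$.

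\begin{proposition}\label{prop:decay}
Suppose that $\Sigma$ satisfies the gap condition. Let $\eta\in L^2(B_{2\epsilon})$ be ASD for $g$, with $d\eta\in C^{1,1/2}_{\delta-1}(B_{2\epsilon})$. Then there is a unique $u\in\cU$ such that $\eta-\cL_{\nabla\hat u}\Phi\in C^{2,1/2}_\delta(B_\epsilon)$. It depends linearly on $\eta$, and
\[
|u|+\|\eta-\cL_{\nabla\hat u}\Phi\|_{C^{2,1/2}_\delta(B_\epsilon)}\le K\big(\|\eta\|_{L^2(B_{2\epsilon})}+\|d\eta\|_{C^{1,1/2}_{\delta-1}(B_{2\epsilon})}\big)
\]
for a constant $K$ independent of $\eta$.
\end{proposition}
\begin{proof}
A non-zero function of rate in $(1,2]$ has non-zero radial second derivative. So the leading term in \eqref{eq:hatu} does not vanish, which gives uniqueness and hence linearity.

Let $D_g=d+d^*_g$. Since $\eta$ is ASD we have $D_g\eta=d\eta+*d\eta$. Schauder estimates on dyadic annuli therefore give $\eta\in C^{2,1/2}_{-4}(B_\epsilon)$. We improve the weight in steps.

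Suppose that $\eta_1=\eta-\cL_{\nabla\hat u}\Phi$ lies in $C^{2,1/2}_\lambda(B_\epsilon)$ for some $u\in\cU$ and some $-4\le\lambda<\delta$. By Lemma \ref{lem:Lie} and \eqref{eq:hatu}, $\eta_1$ is $g$-ASD and square-integrable, and $d\eta_1=d\eta$. Choose $\lambda'\notin\cD$ with $\lambda<\lambda'\le\min(\delta,\lambda+\delta_1)$. As $g-g_C=O(r^{\delta_0})$, we have
\[
D_C\eta_1=D_g\eta_1+(D_C-D_g)\eta_1\in C^{1,1/2}_{\lambda'-1},\qquad \eta_1+*_C\eta_1\in C^{2,1/2}_{\lambda'} .
\]
By the first statement, Proposition \ref{prop:standard}(ii) gives $\eta_1=\sum\zeta_\mu+\eta'$, with $\lambda\le\mu<\lambda'$ and so $\mu\in[-4,0]$. Homogeneous forms of distinct rates below $\lambda'$ are linearly independent modulo $C^{2,1/2}_{\lambda'}$. Thus each $\zeta_\mu$ is a 4-form and, by the second statement, is ASD for $g_C$. Hence $\zeta_\mu\in\cK_\mu$.

A non-zero form of rate $-4$ is not square-integrable, while all the other terms are. So $\zeta_{-4}=0$. By Lemma \ref{lem:modes}, each remaining $\zeta_\mu$ equals $\cL_{\nabla u_\mu}\Phi_C$ for some $u_\mu\in\cU$. Since $\mu+\delta_1\geq\lambda'$, equation \eqref{eq:hatu} shows that $\eta_1-\sum\cL_{\nabla\hat u_\mu}\Phi\in C^{2,1/2}_{\lambda'}$.

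We reach $\lambda'=\delta$ after finitely many steps, with weights that can be fixed in advance. Each step is a bounded operation, so the estimate follows.
\end{proof}

\section{Persistence of singularities and spectral data}\label{sec:gluing}

We now prove Theorems \ref{thm:gluing} and \ref{thm:gap}. The gluing follows Joyce's scheme for smooth compact manifolds \cite[\S13.6]{Joy00}, and the treatment of the necks is as in \cite{Kar}. The new ingredient is the use of Proposition \ref{prop:decay} at the points which stay singular. All constants are independent of $t$.

\subsection{Approximate solutions}
Assume the hypotheses of Theorem \ref{thm:gluing}, and choose $\delta_0,\delta,\epsilon$ as in \S\ref{sec:cones} to suit all the singular points at once.

A closed 4-form on a cone which is $O(r^\lambda)$ has a primitive which is $O(r^{\lambda+1})$. It is found by integrating along rays from the vertex if $\lambda>-4$, and from infinity if $\lambda<-4$. So near $p_i$ we have $\Phi=\Phi_C+d\kappa$ with $\kappa=O(r^{1+\delta_0})$. Likewise, after dilating the end of $X_i$ onto $\{r>tR\}$,
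\[
t^4\Phi_{X_i}=\Phi_C+d\kappa_t,\qquad |\nabla^j\kappa_t|\le K_jr^{1-j}(r/t)^\nu .
\]
Fix $a$ with $4/(4+\delta_0)<a<1$ and put $s=t^a$. Let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and supported in $(-\infty,2)$. Define a closed form $\Xi_t$ on $M^\circ$ to be $t^4\Phi_{X_i}$ on the part of $X_i$ inside $\{r=s\}$, to be $\Phi$ outside the sets $\{r<2s\}$ about the $p_i$, and to be
\[
\Phi_C+d\big(\chi(r/s)\kappa_t+(1-\chi(r/s))\kappa\big)
\]
on the annuli $\{s\le r\le 2s\}$. For small $t$ we obtain a $\Spin(7)$-structure $\Phi_t=\Theta(\Xi_t)$, with metric $g_t$. The error $e_t=\Xi_t-\Phi_t$ is supported in the annuli, and $d\Phi_t=-de_t$.

Let $\varrho$ equal $r$ on the necks $\{tR\le r\le2\epsilon\}$ and on the neighbourhoods $B_{2\epsilon}(q_j)$. Let it be comparable to $t$ on the compact parts of the $X_i$, and to $1$ elsewhere. At the scale $\varrho$, the structures $\Phi_t$ have uniformly bounded geometry, with all derivatives. Set $w=r^\delta$ on each $B_{2\epsilon}(q_j)$ and $w=\varrho^{-4}$ elsewhere. On 4-forms we use the complete norm
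\[
\|\beta\|=\|\beta\|_{L^2}+\sup_{x\in M^\circ}w(x)^{-1}[\beta]_{2,x}.
\]
Note that $w\le Kt^{-4}$. On the annuli we have $[e_t]_{2,x}\le K(s^{\delta_0}+(s/t)^\nu)$, and so
\begin{equation}\label{eq:error}
t^{-4}\|e_t\|\le K\big(t^{a(4+\delta_0)-4}+(s/t)^{4+\nu}\big)\longrightarrow0\quad\text{as }t\to0 .
\end{equation}

\subsection{Solving the torsion-free equation}
We begin with the linear problem.

\begin{proposition}\label{prop:inverse}
There is a linear map $P$ from 4-forms of finite norm to sections of $\Lambda^4_T$, the bundle defined by $\Phi_t$, such that $dP\beta=d\beta$ and $\|P\beta\|\le K_0\|\beta\|$. The self-dual part of $P\beta$ is smooth and vanishes on each $B_\epsilon(q_j)$.
\end{proposition}
\begin{proof}
Let $\beta'$ be the orthogonal projection of $\beta$ to the $L^2$-closure of $d^*\Omega^5_c(M^\circ)$, where the subscript denotes compact support. Then $\beta-\beta'$ is weakly closed. So is $*\beta'$, because it lies in the closure of $d\Omega^3_c(M^\circ)$. Hence $\eta=\beta'-*\beta'$ is ASD, with
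\[
d\eta=d\beta,\qquad\|\eta\|_{L^2}\le2\|\beta\|_{L^2}.
\]
Since $(d+d^*)\eta=d\beta+*d\beta$, Schauder estimates at the scale $\varrho$ give
\[
[\eta]_{2,x}\le K\big(w(x)\|\beta\|+\varrho(x)^{-4}\|\eta\|_{L^2}\big).
\]
Outside the sets $B_{\epsilon/2}(q_j)$, this is at most a multiple of $w(x)\|\beta\|$.

On $B_{2\epsilon}(q_j)$ we have $\Phi_t=\Phi$ for all small $t$, and Proposition \ref{prop:decay} provides $u_j$ with $|u_j|\le K\|\beta\|$. Put
\[
P\beta=\eta-\sum_j\cL_{\chi(r/\epsilon)\nabla\hat u_j}\Phi .
\]
By Lemma \ref{lem:Lie}, the subtracted terms are smooth closed sections of $\Lambda^4_T$, and they are ASD on $B_\epsilon(q_j)$. Their $L^2$ norms, and their $C^{2,1/2}$ norms on $\{\epsilon/2\le r\le2\epsilon\}$, are bounded by multiples of $|u_j|$. The weighted bound on $B_\epsilon(q_j)$ is the estimate in Proposition \ref{prop:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
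By \eqref{eq:Theta}, the structure $\Theta(\Phi_t+\eta)$ is closed if $d\eta=d(e_t+\cN(\eta))$. So it is enough to solve
\begin{equation}\label{eq:fixed}
\eta=P\big(e_t+\cN(\eta)\big).
\end{equation}
We have $[\eta]_{2,x}\le Kt^{-4}\|\eta\|$, and $\cN$ vanishes to second order at $0$. Hence
\[
\|\cN(\eta)-\cN(\eta')\|\le Kt^{-4}(\|\eta\|+\|\eta'\|)\|\eta-\eta'\|
\]
whenever $t^{-4}\|\eta\|$ and $t^{-4}\|\eta'\|$ are small. By \eqref{eq:error}, for small $t$ the right-hand side of \eqref{eq:fixed} is a contraction of the ball $\|\eta\|\le2K_0\|e_t\|$. Let $\eta$ be its fixed point, and set $\tilde\Phi_t=\Theta(\Phi_t+\eta)$.

Write $\eta=\eta_++\eta_-$ for the self-dual and ASD parts. Then $\eta_+$ is smooth, and
\[
d\big(\eta_--\cN(\eta_++\eta_-)\big)=d(e_t-\eta_+).
\]
The operator $d$ has injective symbol on ASD forms, and $|\eta|$ is uniformly small. So this is an overdetermined elliptic system for $\eta_-$, and $\eta$ is smooth. On $B_\epsilon(q_j)$ both $e_t$ and $\eta_+$ vanish. There, Schauder estimates on dyadic annuli improve $\eta\in C^{2,1/2}_\delta$ to $\eta=O(r^\delta)$. Thus $\tilde\Phi_t-\Phi_C=O(r^\delta)$ at $q_j$, as required.

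Finally, $\sup_x[\eta]_{2,x}\to0$ by \eqref{eq:error}, and $\Phi_t=\Phi$ outside regions whose diameters tend to zero. This gives both convergence statements.
\end{proof}

\subsection{The Stiefel manifold}\label{sec:Stiefel}
The cone $\{\sum w_i^2=0\}\subset\CC^5$ has a Ricci-flat K\"ahler metric with $r$ proportional to $|w|^{3/4}$. Its link $V=V_{5,2}$ is simply connected, and its holonomy is $\SU(4)$ \cite{FKMS}. Write
\[
\omega_C=r\,dr\wedge\theta+r^2\omega,\qquad\Omega_C=r^3(dr+ir\theta)\wedge\Omega,
\]
so that $d\theta=2\omega$. The Reeb field $\xi$ has flow $w\mapsto e^{4i\tau/3}w$. The quotient by this flow is the quadric threefold $Q\subset\PP^4$, with its symmetric metric scaled so that $\mathrm{Ric}=8g$. The nearly $G_2$-structures in Theorem \ref{thm:gap} are
\[
\varphi_\vartheta=\theta\wedge\omega+\Re(e^{i\vartheta}\Omega),\qquad\psi_\vartheta=\tfrac12\omega^2-\theta\wedge\Im(e^{i\vartheta}\Omega),
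\]
and they are permuted by the Reeb flow.

We work on $S=V/\mu_3$, where the Reeb flow has period $\pi/2$. A horizontal form $b$ has \emph{charge} $n$ if $\cL_\xi b=inb$; necessarily $n\in4\Z$. Such a form is a form on $Q$ with values in $K_Q^{-n/4}$. Its exterior derivative is $db=d_Hb+in\theta\wedge b$, where $d_H$ corresponds to the Chern connection, and $d_H^2b=-2in\,\omega\wedge b$.

\begin{lemma}\label{lem:Casimir}
\textup{(i)} On primitive $(1,1)$-forms on $Q$, every eigenvalue of the Hodge Laplacian is at least $\frac{32}{3}$.

\textup{(ii)} On functions on $S$, the first positive eigenvalue of the Laplacian is $16$. If $f$ is a corresponding eigenfunction, then $\nabla(r^2f)$ preserves $\Omega_C$.
\end{lemma}
\begin{proof}
On the symmetric space $Q=\SO(5)/(\SO(3)\times\SO(2))$, the Hodge Laplacian is the Casimir operator \cite{IT}. Killing 1-forms have eigenvalue $16$, which fixes the normalization. So on the representation of highest weight $(k_1,k_2)$, with integers $k_1\geq k_2\geq0$, the Laplacian is
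\[
\tfrac83\big(k_1(k_1+3)+k_2(k_2+1)\big).
\]
The three smallest values are $0$, $\frac{32}3$ and $16$, for the trivial, vector and adjoint representations. The trivial representation does not occur in primitive $(1,1)$-forms, since $b_2(Q)=1$. This proves (i).

A non-zero function of charge $n\neq0$ has $d_H^2f\neq0$, so $\|df\|^2>n^2\|f\|^2\geq16\|f\|^2$. Functions of charge $0$ are functions on $Q$. By Frobenius reciprocity they contain no copy of the vector representation and one copy of the adjoint representation. For $f$ in the latter, $r^2f$ is a Hamiltonian for the action of $\SO(5)$ on the cone. Its gradient belongs to the action of $\mathfrak{so}(5,\CC)$, which preserves $\Omega_C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Fix $0<m\le4$, and let $E$ be the $(-m)$-eigenspace of $d*$ on exact 4-forms on $S$. It depends only on the metric and orientation. For each $\vartheta$, Proposition \ref{prop:LS} gives an orthogonal splitting $E=E'_\vartheta\oplus E^{27}_\vartheta$. We must show that $E^{27}_\vartheta=0$.

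By Lemma \ref{lem:Casimir}(ii), $E'_\vartheta=0$ if $m<4$. If $m=4$, then $E'_\vartheta$ consists of the pull-backs of the forms
\[
\cL_{\nabla u}\big(\tfrac12\omega_C^2+\Re(e^{i\vartheta}\Omega_C)\big)=\tfrac12\cL_{\nabla u}\omega_C^2,\qquad u=r^2f,\quad\Delta f=16f.
\]
In both cases $E'_\vartheta$ is independent of $\vartheta$. Hence so is $E^{27}=E^{27}_\vartheta$, and this space is invariant under the Reeb flow.

After complexifying, it suffices to consider $\alpha$ with $*\alpha\in E^{27}$ and $\cL_\xi\alpha=in\alpha$. By conjugation we may assume $n\geq0$. We have $\alpha\wedge\varphi_\vartheta=0$ and $\alpha\wedge\psi_\vartheta=0$ for every $\vartheta$. So the products of $\alpha$ with $\theta\wedge\omega$, $\omega^2$, $\Omega$ and $\bar\Omega$ all vanish, which means that
\[
\alpha=\theta\wedge b+c'+c'',
\]
where $b,c',c''$ are horizontal primitive forms of types $(1,1)$, $(2,1)$, $(1,2)$. The horizontal Hodge star sends them to $-\omega\wedge b$, $ic'$, $-ic''$. Therefore
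\begin{align*}
*\alpha&=-\omega\wedge b-i\theta\wedge(c'-c''),\\
d\alpha&=2\omega\wedge b+d_H(c'+c'')+\theta\wedge\big(in(c'+c'')-d_Hb\big).
\end{align*}
The equation $d\alpha=-m{*\alpha}$, together with the $\theta$-component of $d{*\alpha}=0$, gives
\begin{gather}
d_Hb=i(n-m)c'+i(n+m)c'',\label{eq:b}\\
d_Hc'=\tfrac12(m-2+n)\,\omega\wedge b,\qquad d_Hc''=\tfrac12(m-2-n)\,\omega\wedge b.\label{eq:c}
\end{gather}

Suppose first that $n\geq4$. Applying Stokes' theorem to $\theta\wedge\bar b\wedge c''$ and using \eqref{eq:b}--\eqref{eq:c}, we find
\[
(n+m)\|c''\|_{L^2}^2+\tfrac12(n+2-m)\|b\|_{L^2}^2=0 .
\]
So $b=0$ and $c''=0$. By \eqref{eq:b}, either $c'=0$ or $n=m=4$. In the second case $c'$ is $d_H$-closed by \eqref{eq:c}, and it is an eigenform of the horizontal star. It is then a $\bar\partial$-harmonic $(2,1)$-form with values in $K_Q^{-1}$. But
\[
H^1(Q,\Omega^2_Q\otimes K_Q^{-1})=H^1(Q,TQ)=0,
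\]
since the quadric is infinitesimally rigid. Hence $\alpha=0$.

Now suppose that $n=0$, so that $b$ and $c=c'+c''$ are forms on $Q$. With the Hodge star of $Q$, the equations say that $db=-m{*c}$ and $dc=(m-2)\,\omega\wedge b$. Since $*c$ is primitive, $d{*b}=-\omega\wedge db=0$. Therefore
\[
\Delta b=-{*d}{*db}=-m{*dc}=m(m-2)b .
\]
As $m(m-2)\le8<\frac{32}3$, Lemma \ref{lem:Casimir}(i) gives $b=0$, and then $c=0$.

This proves the gap condition on $S$. It passes to quotients because eigenforms can be pulled back.
\end{proof}

\begin{remark}
The quotient by $\mu_3$ is needed. On $V$ itself, \eqref{eq:b}--\eqref{eq:c} have a solution with $n=m=\frac43$, coming from $H^1(Q,\Omega^2_Q(1))\cong\CC$. It corresponds to the smoothing $\sum w_i^2=t$. The spectrum of $V$ has been studied in supergravity \cite{CDDF}, and the link between primitive $(1,1)$-forms and eigenforms of $d*$, with the eigenvalue $\frac{32}{3}$, appears in \cite{PY}.
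\end{remark}

\section{Examples from Calabi--Yau geometry}\label{sec:CY}

It remains to find a conifold to which Theorems \ref{thm:gluing} and \ref{thm:gap} apply. We follow Joyce \cite{Joy99}, who divides a Calabi--Yau orbifold by an antiholomorphic involution with isolated fixed points. We use a hypersurface which is not an orbifold.

\subsection{A hypersurface of degree 14}
Let $W=\PP(1,1,1,1,4,6)$, with coordinates $z\in\CC^4$, $x$, $y$ of weights $1$, $4$, $6$. Define
\[
\sigma[z_0,z_1,z_2,z_3,x,y]=[\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar x,\bar y].
\]
This is an antiholomorphic involution of $W$, since $x$ and $y$ have even weights. The open set $W^\circ=\{z\neq0\}$ is the total space of $\cO(4)\oplus\cO(6)\to\PP^3$. The involution covers a fixed-point-free involution of $\PP^3$, so it acts freely on $W^\circ$.

Every monomial of weighted degree $14$ has even degree in $z$. Hence $F\mapsto\overline{F\circ\sigma}$ is a real structure on the space of polynomials of degree $14$, and the real polynomials are Zariski dense. We choose a general real $F$, scaled so that
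\[
F=x^2y+y^2A_2+x^3B_2+xyC_4+x^2D_6+yE_8+xG_{10}+H_{14},
\]
where the coefficients are forms in $z$ of the indicated degrees. Put $Y=\{F=0\}$ and $Y^\circ=Y\cap W^\circ$.

\begin{lemma}\label{lem:Y}
The set $Y^\circ$ is smooth, connected and simply connected. Its complement in $Y$ consists of two points $p,q$, both fixed by $\sigma$, at which $Y$ has the germs
\[
C_p=\CC^4/\mu_4,\qquad C_q=\{x^2+z_0^2+z_1^2+z_2^2+z_3^2=0\}/(\mu_3\times\langle\iota\rangle).
\]
Here $\mu_4$ and $\mu_3$ act by scalars, and $\iota(z,x)=(-z,x)$. The variety $Y$ is normal, with canonical singularities and trivial canonical bundle.
\end{lemma}
\begin{proof}
The monomials of degree $14$ embed the smooth simply connected 5-fold $W^\circ$ in a projective space. The first claim follows from Bertini's theorem and the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}.

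On $\{z=0\}$ the equation is $x^2y=0$, which gives $p=[0,1,0]$ and $q=[0,0,1]$. In the chart $x=1$, the group $\mu_4$ is generated by $(z,y)\mapsto(iz,-y)$, and $\partial F/\partial y\neq0$ at the origin. Eliminating $y$ gives $C_p$.

In the chart $y=1$, the group $\mu_6$ acts by $(z,x)\mapsto(\zeta z,\zeta^4x)$, and this action is that of $\mu_3\times\langle\iota\rangle$. The function $F$ is semi-invariant and equals $x^2+A_2(z)$ up to terms of higher order. The quadratic form $A_2$ is non-degenerate as $F$ is general. The equivariant Morse lemma now gives $C_q$. The group acts freely away from the vertex, because $z=0$ forces $x=0$ on the quadric cone.

Both germs are quotients of canonical singularities by finite groups which act freely off the vertex and preserve a holomorphic volume form. So they are normal, Gorenstein and canonical. The weights sum to $14$, so adjunction gives a nowhere-vanishing holomorphic 4-form on $Y^\circ$.
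\end{proof}

Both $C_p$ and $C_q$ are Ricci-flat K\"ahler cones with smooth links. For $C_q$ we use the metric of \S\ref{sec:Stiefel}, noting that $\iota\in\SO(5)$.

\subsection{The initial conifold}
We need the following results on singular Calabi--Yau metrics.

\begin{proposition}[\cite{EGZ,Zhang}]\label{prop:CY}
Let $Y$ be a normal projective variety with canonical singularities and trivial canonical bundle, and let $L$ be an ample line bundle.

\textup{(i)} The class $c_1(L)$ contains a unique Ricci-flat K\"ahler current with bounded local potentials. It is a smooth K\"ahler metric $g$ on the regular locus.

\textup{(ii)} Suppose that the germ of $Y$ at a point is isomorphic to the germ at the vertex of a Ricci-flat K\"ahler cone $(C,g_C,I_C)$ with smooth link. Then a punctured neighbourhood of the point can be identified with some $B_\epsilon\subset C$ by a diffeomorphism under which $g-g_C$ and $I-I_C$ are $O(r^{\delta_0})$, for some $\delta_0>0$. Here $I$ is the complex structure of $Y$.
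\end{proposition}

Part (i) is due to Eyssidieux--Guedj--Zeriahi. Part (ii) was proved in \cite{HS} for smoothable $Y$ and a large class of cones; see also \cite{CS}. Zhang's theorem is local. It applies to any singular Ricci-flat K\"ahler metric with bounded potential on an isolated log terminal algebraic singularity, provided that the two steps of the stable degeneration of the singularity give the same cone, with smooth link. For the germ of a Ricci-flat K\"ahler cone, both steps give the cone itself \cite{LX}.

We apply this to our hypersurface, with $L=\cO(12)$. Let $\omega_Y$ be the K\"ahler form and $\Omega_Y$ a normalized holomorphic volume form. Uniqueness gives $\sigma^*\omega_Y=-\omega_Y$, and we choose the phase of $\Omega_Y$ so that $\sigma^*\Omega_Y=\bar\Omega_Y$. Then $\Phi=\frac12\omega_Y^2+\Re\Omega_Y$ descends to the smooth manifold $Z^\circ=Y^\circ/\sigma$, which has fundamental group $\Z_2$.

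\begin{proposition}\label{prop:Z}
The space $Z=Y/\sigma$ is a $\Spin(7)$-conifold with singular points $p$ and $q$. The cones are $C_p/\sigma_0$ and $C_q/\sigma_0$, where in each case $\sigma_0$ is an antiholomorphic isometric involution acting freely on the link. The link at $q$ satisfies the gap condition.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:CY} and Lemma \ref{lem:equivariant}, we have conical coordinates at $p$ and $q$ in which $\sigma$ is induced by an isometry $\sigma_0$ of the link. This isometry acts freely because $\sigma$ acts freely on $Y^\circ$. By Lemma \ref{lem:parallel}, $\omega_Y$ and $\Omega_Y$ converge at rate $\delta_0$ to the K\"ahler form of the cone and to a normalized parallel $(4,0)$-form. In the limit, $\sigma_0$ reverses the first and conjugates the second. So $Z$ is a conifold. The link at $q$ is covered by $(V/\mu_3,\varphi_\vartheta)$ for some $\vartheta$, and Theorem \ref{thm:gap} applies.
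\end{proof}

\subsection{Holonomy \texorpdfstring{$\Spin(7)$}{Spin(7)}}
The resolution that we use at $p$ is due to Joyce \cite{Joy99}. We recall it in coordinate-free form.

At $p$, the involution $\sigma_0$ lifts to an antilinear isometry $J$ of $(\CC^4,I)$. Its square lies in $\mu_4$ and commutes with $J$, so it is $\pm1$. Since $\sigma_0$ acts freely, $J^2=-1$. Thus the cone of $Z$ at $p$ is $\R^8/Q_8$, where $Q_8$ is the quaternion group generated by $I$ and $J$.

Let $\omega_I,\omega_J,\omega_{IJ}$ be the three K\"ahler forms. A normalized $(4,0)$-form for $I$ which is conjugated by $J$ equals $\pm\frac12(\omega_J+i\omega_{IJ})^2$. After replacing $J$ by the other lift $IJ$ if necessary, we therefore have
\[
\Phi_C=\tfrac12\big(\omega_I^2+\omega_J^2-\omega_{IJ}^2\big)=\tfrac12\omega_J^2+\Re\Omega_J,\qquad\Omega_J=-\tfrac12(\omega_{IJ}+i\omega_I)^2 .
\]
So $\Phi_C$ also comes from a Calabi--Yau structure with complex structure $J$.

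Resolve $(\R^8,J)/\langle J\rangle$ by the total space of $K_{\PP^3}$, with Calabi's Ricci-flat metric \cite{Cal}. This metric has a radial potential and rate $-8$. The map $I$ lifts to an antiholomorphic isometric involution, which conjugates $\Omega_J$ and has no fixed points on $\PP^3$. The quotient $X_p$ is a smooth AC $\Spin(7)$-manifold of rate $-8$, with cone $(\R^8/Q_8,\Phi_C)$ and fundamental group $\Z_2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:gluing} to $Z$, gluing in $X_p$ at $p$ and keeping $q$. For small $t$ we obtain a conifold $M$ with the single singular point $q$. Its link is $V/\Gamma$, where $\Gamma$ is generated by $\mu_3\times\langle\iota\rangle$ and a lift of $\sigma_0$, and so has order $12$.

The homomorphisms from $Q_8$ to $\pi_1(Z^\circ)$ and to $\pi_1(X_p)$ are surjective, with kernels $\langle I\rangle$ and $\langle J\rangle$ respectively. By van Kampen's theorem, $M^\circ$ is simply connected. Its holonomy group $H\subseteq\Spin(7)$ is therefore connected.

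By the Ambrose--Singer theorem, a holonomy algebra is spanned by finitely many parallel transports of curvature endomorphisms. So its dimension cannot increase in a $C^2$ limit on compact sets. Rescalings of $M$ at $q$ converge to the cone, whose holonomy algebra is $\mathfrak{su}(4)$, and hence $\dim H\geq15$. The only subalgebras of $\mathfrak{so}(7)$ of dimension at least $15$ are $\mathfrak{so}(7)$ and the conjugates of $\mathfrak{so}(6)$. Thus $H$ is $\Spin(7)$ or a conjugate of $\Spin(6)=\SU(4)$.

In the second case $M^\circ$ carries a non-zero parallel 2-form. By Lemma \ref{lem:parallel}, so does $C_q/\sigma_0$. The pull-back of this form to the quadric cone, which has holonomy $\SU(4)$, is a multiple of $\omega_C$. This is impossible, because $\sigma_0^*\omega_C=-\omega_C$. Hence $H=\Spin(7)$.
\end{proof}

\subsection{Desingularization}
To prove Theorem \ref{thm:limit}, we need an AC manifold with cone $C_q/\sigma_0$.

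\begin{lemma}\label{lem:resolution}
There is a quasi-projective crepant resolution $\hat C\to C_q$ to which $\sigma_0$ lifts as a free antiholomorphic involution.
\end{lemma}
\begin{proof}
The quotient of the quadric cone by $\mu_3$ has the crepant resolution $K_Q=\cO_Q(-3)$. The fixed locus of $\iota$ on $K_Q$ is the surface $\{x=0\}$ in the zero section, and $\iota$ acts by $-1$ on its normal bundle. So $K_Q/\iota$ has transverse $A_1$ singularities along this surface, and blowing it up gives a crepant resolution $\hat C$. Projection to $[z]$ defines a morphism $\hat C\to Q/\iota=\PP^3$.

Lift $\sigma_0$ to an antiholomorphic isometry $\tilde\sigma$ of the quadric cone. It commutes with dilations, so it is the restriction of an antilinear map of $\CC^5$. It normalizes $\mu_3\times\langle\iota\rangle$. Hence it commutes with $\iota$, preserves the $z$-space and the $x$-axis, and acts on $\hat C$.

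The element $\tilde\sigma^2\in\mu_3\times\langle\iota\rangle$ acts on the $x$-axis by a positive number, so it is $1$ or $\iota$. Suppose that $\tilde\sigma^2=1$. Then $\tilde\sigma$ and $\iota\tilde\sigma$ are real structures on $\CC^5$, and a multiple of the quadratic form is real for both. Its restrictions to the two real subspaces differ by a change of sign on the $z$-space. One of them is therefore indefinite, which gives a fixed point of $\sigma_0$ on the link, a contradiction. So $\tilde\sigma^2=\iota$. Thus $\tilde\sigma$ is a quaternionic structure on the $z$-space, and it acts freely on $\PP^3$. Hence $\sigma_0$ acts freely on $\hat C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
On a crepant resolution of a 4-dimensional Ricci-flat K\"ahler cone with a parallel holomorphic volume form, each compactly supported K\"ahler class contains a Ricci-flat K\"ahler form $\hat\omega$ with $\hat\omega-\omega_C=O(r^\nu)$ for every $\nu>-8$ \cite{vC}. This form is unique \cite[Theorem 3.1]{CH}.

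The link of $C_q$ has $b_2=0$, so every K\"ahler class on $\hat C$ is compactly supported. If $\kappa$ is one such class, then so is $\kappa-\sigma_0^*\kappa$. By uniqueness, the Ricci-flat form in this class satisfies $\sigma_0^*\hat\omega=-\hat\omega$. The holomorphic volume form of the cone extends to $\hat C$ and is conjugated by $\sigma_0$. By Lemma \ref{lem:resolution}, $X_q=\hat C/\sigma_0$ is a smooth AC $\Spin(7)$-manifold of rate $-7$, whose cone is that of $M$ at $q$.

Now apply Theorem \ref{thm:gluing} to $M$, with $k=1$ and $l=0$. We obtain torsion-free $\Spin(7)$-structures on a smooth compact manifold which converge to $M$ in the Gromov--Hausdorff sense, and in $C^2$ on compact subsets of $M^\circ$. By the semicontinuity used in the proof of Theorem \ref{thm:main}, their holonomy algebras have dimension at least $21$ for small $t$. So their holonomy is $\Spin(7)$.
\end{proof}

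\end{document}
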